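\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}

\title[The prime geodesic theorem]{On the error term in the prime geodesic theorem\\ for the modular group}
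\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By estimating a double sum of Kloosterman sums beyond what Weil's bound and the Kuznetsov formula give, we improve the error term in the prime geodesic theorem for $\mathrm{PSL}_2(\Z)$ from $O(x^{9/13+\eps})$ to $O(x^{29/42+\eps})$. The latter bound was previously available only as a consequence of the zero-free half-plane $\mathrm{Re}\,s>7/8$ for Dirichlet $L$-functions. With that half-plane, our exponent is $233/338$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Prime geodesics and class numbers}
Let $\Gamma=\mathrm{PSL}_2(\Z)$. For a hyperbolic conjugacy class $\{\gamma\}$ of $\Gamma$, write $N(\gamma)$ for its norm and $\{\gamma_0\}$ for the underlying primitive class. The prime geodesic theorem states that
\begin{equation}\label{eq:pgt}
\Psi_\Gamma(x):=\sum_{N(\gamma)\le x}\log N(\gamma_0)=x+O_\eps(x^{\vartheta+\eps})
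\end{equation}
for some $\vartheta<1$. Sarnak \cite{Sa} showed that this is a mean value formula for class numbers. Let $h(d)$ be the number of proper classes of primitive binary quadratic forms of non-square discriminant $d>0$, and let $\varepsilon_d=(t+u\sqrt d)/2$ come from the fundamental solution of $t^2-du^2=4$. Then \eqref{eq:pgt} gives
\begin{equation}\label{eq:sarnak}
\sum_{\varepsilon_d\le x}h(d)=\mathrm{li}(x^2)+O_\eps(x^{2\vartheta+\eps}).
\end{equation}

The Selberg trace formula yields $\vartheta=3/4$, and $\vartheta=1/2$ is conjectured. Iwaniec \cite{Iw} obtained $35/48$ by means of the Kuznetsov formula. This was lowered to $7/10$ by Luo and Sarnak \cite{LS} and to $71/102$ by Cai \cite{Ca}. Soundararajan and Young \cite{SY}, building on work of Bykovskii \cite{By}, reached $25/36$. They treated a smoothed count by the estimate of Luo and Sarnak, and removed the smoothing by evaluating short sums of $L$-values. Recently Acosta Reche \cite{AR} obtained $0.69359\ldots$ from a zero-density estimate, and Kaneko \cite{Ka} obtained $9/13$ from the quadratic large sieve.

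Both \cite[Appendix]{AR} and \cite[Theorem 1.2]{Ka} also show that a zero-free half-plane $\mathrm{Re}\,s>\sigma$ for Dirichlet $L$-functions gives
\begin{equation}\label{eq:old}
\vartheta=\frac12+\frac1{7-2\sigma}.
\end{equation}
The preprint \cite{OAI} gives a proof of such a half-plane with $\sigma=7/8$, for which \eqref{eq:old} equals $29/42$. In this paper we improve both Kaneko's exponent and \eqref{eq:old}.

\subsection{Main Results}
Our first theorem uses no information about zeros.

\begin{theorem}\label{thm:main}
The formulas \eqref{eq:pgt} and \eqref{eq:sarnak} hold with
\[
\vartheta=\frac{29}{42}=0.690476\ldots
\]
\end{theorem}

For comparison, $9/13=0.692307\ldots$. In the second theorem we state the zero-free half-plane as a hypothesis, so that the dependence on \cite{OAI} is visible and refinements such as \cite{Li} can be inserted.

\begin{theorem}\label{thm:zf}
Let $\frac56\le\sigma\le\frac9{10}$, and assume that $L(s,\chi)\ne0$ for $\mathrm{Re}\,s>\sigma$ and every primitive quadratic character $\chi$. Then \eqref{eq:pgt} and \eqref{eq:sarnak} hold with $\vartheta=\frac12+\frac8{51-10\sigma}$. In particular, $\sigma=\frac78$ gives
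\[
\vartheta=\frac{233}{338}=0.689349\ldots
\]
\end{theorem}

This is smaller than \eqref{eq:old} whenever $\sigma>5/6$. Both theorems come from a new bound for Kloosterman sums. Let $\Phi$ be smooth and supported in $[\frac12,2]^2$, with all derivatives $O(1)$. For real $X\ge2$ and $K,Q\ge1$ put
\begin{equation}\label{eq:S}
\cS(K,Q)=\frac1{KQ}\sum_{k,c\ge1}\Phi\Big(\frac kK,\frac cQ\Big)S(k^2,1;c)\,e\Big(\frac{kX}c\Big).
\end{equation}

\begin{theorem}\label{thm:kl}
If $Q\le X$ and $\Delta:=Q/K\ge X^{19/42}$, then
\[
\cS(K,Q)\ll_\eps X^\eps\big(X^{4/9}\Delta^{-5/36}+X^{3/8}\big).
\]
\end{theorem}

\begin{remark}
The conjectured exponent $1/2$ remains open. The limit of our argument is $11/16$, so it does not improve the exponent $2/3$ that follows from the Lindel\"of hypothesis for quadratic Dirichlet $L$-functions \cite{SY}.
\end{remark}

\subsection{Relation with the Luo--Sarnak bound}
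In the application $X$ is about $\sqrt x$, and $\Delta$ is the length of an interval of traces. Weil's bound and the Kuznetsov formula give, respectively, $\cS\ll X^\eps Q^{1/2}$ and $\cS\ll X^{1+\eps}(Q\Delta)^{-1/2}$ (see Lemma~\ref{lem:known}). Their geometric mean $X^{1/2+\eps}\Delta^{-1/4}$ corresponds to the estimate of Luo and Sarnak. The papers \cite{Ca,SY,AR,Ka} keep this estimate and improve the treatment of very short intervals. We keep their treatment of very short intervals and improve the other ingredient: Theorem~\ref{thm:kl} is stronger than $X^{1/2}\Delta^{-1/4}$ as soon as $\Delta<X^{1/2}$.

Several steps of the proof have well-known models. Cauchy's inequality followed by reciprocity and Poisson summation is a standard device of the delta method (see, e.g., \cite{Mu}). The passage from bilinear forms to spacing problems follows the spirit of Bombieri and Iwaniec \cite{BI} and Fouvry and Iwaniec \cite{FI}, and one of our spacing problems is solved by a theorem of Robert and Sargos \cite{RS}. The main new estimate is Proposition~\ref{prop:bil}.

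\subsection{Outline of the proof}
Put $T=KX/Q$. We enlarge the second argument of $S(k^2,1;c)$ to a range slightly shorter than $T^2$, and show that the resulting mean square is no larger than its diagonal (see Section~\ref{sec:kl}). The off-diagonal terms form a bilinear form over pairs of Farey fractions. In it the two copies of $k$ are coupled by a phase of a moderate size $B$. Separating them directly costs a factor $B^{1/2}$, which leads back exactly to the Luo--Sarnak bound.

In Section~\ref{sec:bil} we recover part of this loss by treating neighbouring fractions together. On suitable boxes the coupling depends only on one linear combination of the variables. The bilinear form is then a matrix-valued convolution, and the columns of its symbol are almost orthogonal on average. Section~\ref{sec:boundary} deduces bounds for short sums of $L$-values, and Section~\ref{sec:proofs} removes the smoothing (see Table~\ref{tab}). The results quoted from the literature are gathered in Section~\ref{sec:prelim}.

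\subsection{Notation}
As usual $e(x)=e^{2\pi ix}$, $\hat f(\xi)=\int f(x)e(-\xi x)\,dx$, and $S(m,n;c)$ is the Kloosterman sum. In a fraction $\bar a/c$, the bar denotes the inverse modulo $c$. The value of $\eps>0$ may change from line to line, and implied constants may depend on it. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$, where $T$ is the large parameter at hand. We fix a smooth function $\psi$ supported in $[\frac12,2]$ with $\sum_{j\ge0}\psi(x/2^j)=1$ for $x\ge1$.

\section{Class numbers and Kloosterman sums}\label{sec:prelim}

This section recalls the expression of $\Psi_\Gamma$ by $L$-values, the approximation of these values by Dirichlet series, and the known bounds for \eqref{eq:S}.

\subsection{The Kuznetsov--Bykovskii formula}
For $n\ge3$ write $n^2-4=df^2$ with $d$ a fundamental discriminant, and put
\begin{equation}\label{eq:zagier}
L(s,n^2-4)=L(s,\chi_d)\sum_{ab\mid f}\frac{\mu(a)\chi_d(a)}{a^sb^{2s-1}}=\sum_{q\ge1}\frac{\lambda_q(n^2-4)}{q^s}.
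\end{equation}
Then $L(1,n^2-4)\ll n^\eps$. By \cite[Proposition 2.2 and Lemma 2.3]{SY},
\begin{gather}
\Psi_\Gamma(x)=2\sum_{3\le n\le x^{1/2}+x^{-1/2}}\sqrt{n^2-4}\,L(1,n^2-4),\label{eq:KB}\\
\lambda_q(n^2-4)=\sum_{l^2c=q}\frac1c\sum_{k\bmod c}S(k^2,1;c)\,e\Big(\frac{kn}c\Big).\label{eq:lambda}
\end{gather}
We use the bound of Luo and Sarnak in the form of \cite[Theorem 3.1]{SY}. Let $x^{1/2+\eps}\le Y\le x/\log x$, and let $g\in C_0^\infty((0,Y))$ be real with $\int g=1$ and $\int|g^{(j)}|\ll_jY^{-j}$. Then
\begin{equation}\label{eq:smooth}
\int\big(\Psi_\Gamma(x+u)-x-u\big)g(u)\,du\ll x^{7/8+\eps}Y^{-1/4}.
\end{equation}

\subsection{Truncation}
For $Z\ge1$ put
\[
\cI_Z(n)=\sum_{q\ge1}\frac{\lambda_q(n^2-4)}qe^{-q/Z}-L(1,n^2-4).
\]

\begin{lemma}\label{lem:tail}
Let $X$ be large, $1\le Z\le X$ and $1\le\Delta\le X^{1/2}$, and let $n$ run over $|n-X|\le2\Delta$.
\begin{enumerate}[label=\textup{(\roman*)}]
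\item We have $\cI_Z(n)\ll X^{1/3+\eps}Z^{-1/2}$.
\item If $Z\ge X^{2/3}$, then $\sum_n|\cI_Z(n)|\ll X^\eps\Delta^{5/6}$.
\item Under the hypothesis of Theorem~\ref{thm:zf}, $\cI_Z(n)\ll X^\eps Z^{\sigma-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is from \cite[Section 5]{SY}, and (ii), (iii) are from \cite[Proposition 3.1 and Section 5]{Ka}. We recall the arguments. For $0<c<1$,
\[
\cI_Z(n)=\frac1{2\pi i}\int_{(c)}L(s,n^2-4)\Gamma(s-1)Z^{s-1}\,ds.
\]
For (i) take $c=\frac12$ and use the bound $L(\frac12+it,\chi_d)\ll d^{1/6+\eps}(1+|t|)^{O(1)}$ of \cite{CI}. For (iii) take $c=\sigma+\eps$. There the hypothesis gives $L(s,\chi_d)\ll(d|s|)^\eps$, by the Borel--Carath\'eodory and three-circles theorems.

For (ii) let $R_Y(d)=\sum_m\chi_d(m)(e^{-m/Y}-1)/m$. If $d\le D$, the terms $m>D^2$ contribute $O(1/D)$. Cubing each dyadic piece of the remaining sum and applying the quadratic large sieve \cite[Corollary 3]{HB}, we get $\sum_{d\le D}|R_Y(d)|^6\ll D^\eps(1+DY^{-3})$. By \eqref{eq:zagier}, $|\cI_Z(n)|\le\sum_{ab\mid f}(ab)^{-1}|R_{Z/ab^2}(d)|$, and by the theory of Pell's equation each $d$ arises from $O(\log X)$ values of $n$. Hence
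\[
\sum_n|\cI_Z(n)|^6\ll X^\eps\sum_{a,b\ge1}\frac1{(ab)^6}\Big(1+\frac{X^2}{(ab)^2}\frac{a^3b^6}{Z^3}\Big)\ll X^\eps,
\]
and (ii) follows from H\"older's inequality.
\end{proof}

\subsection{The two classical bounds}

\begin{lemma}\label{lem:known}
Let $1\le K\le Q\le X$ and $T=KX/Q$. Then $\cS(K,Q)\ll X^\eps\min\{Q^{1/2},TK^{-1/2}\}$. The bound $\cS(K,Q)\ll Q^{1/2+\eps}$ holds for all $K,Q\ge1$.
\end{lemma}

\begin{proof}
The bound $Q^{1/2+\eps}$ follows from Weil's estimate. For the other one put $\Delta=Q/K$. Regard $(c/Q)\Phi(k/K,c/Q)$ as a function of $k/K$ and $\Delta k/c$, and apply Fourier inversion in the first variable. It then suffices to show that
\begin{equation}\label{eq:kuz}
\sum_{k\le2K}\alpha_k\sum_c\frac{S(k^2,1;c)}c\,\phi\Big(\frac{4\pi k}c\Big)\ll X^\eps TK^{1/2},\qquad\phi(y)=\phi_0(\Delta y)e^{iXy/2}.
\end{equation}
Here $|\alpha_k|\le1$, and $\phi_0$ has bounded derivatives and support in a fixed compact subset of $(0,\infty)$.

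We apply the Kuznetsov formula for $\Gamma$ \cite[Theorem 1]{DI}; there are no exceptional eigenvalues. Maass forms and Eisenstein series are weighted by a constant multiple of
\[
\check\phi(t)=\int_0^\infty\frac{J_{2it}(y)-J_{-2it}(y)}{\sinh\pi t}\,\phi(y)\frac{dy}y.
\]
For $|t|\le1$, one integration by parts gives $\check\phi(t)\ll X^\eps/T$. For $|t|\ge1$ insert the power series of the Bessel functions. We have $|\sinh(\pi t)\Gamma(j+1\pm2it)|^{-1}\ll|t|^{-1/2}$. The integral $\int\phi(y)y^{2j\pm2it-1}dy$ is $O(C^jT^{-1/2})$ when $|t|\asymp T$, by the second derivative test, and $O(C^j(T+|t|)^{-4})$ otherwise, for some constant $C$. Thus $\check\phi(t)\ll X^\eps T^{-1}(1+|t|/T)^{-3}$. Holomorphic forms of weight $l$ carry a weight $O(C^l/l!)$.

The spectral large sieve \cite[Theorem 2]{DI} bounds the mean square of a linear form $\sum_{m\le N}a_m\rho_j(m)$ in normalized Fourier coefficients, over each of the three parts of the spectrum up to height $Y\ge1$, by $O((Y^2+N^{1+\eps})\sum|a_m|^2)$. By Cauchy's inequality the left side of \eqref{eq:kuz} is therefore $\ll X^\eps(T^2+K^2)^{1/2}K^{1/2}$. Finally $K\le T$.
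\end{proof}

\subsection{Two spacing estimates}
If $x_1,\dots,x_n$ are real numbers at mutual distance at least $\delta$, and $I$ is an interval, then by \cite{MV}
\begin{equation}\label{eq:MV}
\int_I\Big|\sum_je(x_jv)\Big|^2dv\ll(|I|+\delta^{-1})\,n.
\end{equation}
By \cite[Theorem 2]{RS}, for $K\ge1$ and $\delta>0$,
\begin{equation}\label{eq:RS}
\#\big\{K<k_1,\dots,k_4\le2K:\ |k_1^{1/2}+k_2^{1/2}-k_3^{1/2}-k_4^{1/2}|\le\delta K^{1/2}\big\}\ll K^\eps(K^2+\delta K^4).
\end{equation}

\section{Bilinear forms over Farey fractions}\label{sec:bil}

Here we estimate the bilinear form that will arise in Section~\ref{sec:kl}. Fix $\delta>0$ and compact intervals $\cJ_0\subset\cJ_1\subset\cJ\subset(0,\infty)$, each in the interior of the next. Let $T$ be large, let $K,H,M$ be positive, put
\[
B=K^2/H,\qquad D=K^2/T,\qquad\varpi=M^2/H,
\]
and assume that
\begin{equation}\label{eq:hyp}
T^{1/2}\le K\le T^{1-\delta},\qquad H\le T^{1-\delta},\qquad B\le T^{2/3},\qquad1\ll M\le T.
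\end{equation}
Thus $D\ge1$, $H\ge1$ and $B/D=T/H\ge T^\delta$.

Let $\cZ$ be the set of numbers $z=\varpi r/s$ with $(r,s)=1$ and $s/M\in\cJ_0$. It has period $\varpi$, there are $O(M^2)$ points in a period, and distinct points are $\gg1/H$ apart. For $z\in\cZ$ and $k\ge1$ put
\[
y=\Big(\frac{kM}{Ks}\Big)^{1/2},\qquad a(z,k)=e\Big(\frac{k^2\bar r}s\Big).
\]
Primed letters refer to a second pair $(z',k')$. Let
\begin{equation}\label{eq:P}
P(t,y,y')=2Tt^{-1/2}(y-y')+B\,\Theta(t,y,y'),
\end{equation}
where $\Theta$ is real and smooth on $\cJ^3$, has all derivatives $O(1)$, and satisfies
\begin{equation}\label{eq:nondeg}
\Theta_{yy'},\ \Theta_{yyy'},\ \Theta_{yy'y'}\ge c_0
\end{equation}
for a fixed $c_0>0$. Let $\Omega$ be smooth and supported in $\cJ_0^5$, with all derivatives $O(1)$, and put
\begin{equation}\label{eq:B}
\cB=\sum_{z\in\cZ\bmod\varpi}\ \sum_{z'\in\cZ}\ \sum_{k,k'}a(z,k)\overline{a(z',k')}\,\Omega\Big(z-z',y,y',\frac sM,\frac{s'}M\Big)e\big(P(z-z',y,y')\big).
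\end{equation}
The trivial bound is $\cB\ll M^2HK^2$; it needs only $K,H,M\gg1$.

\begin{proposition}\label{prop:bil}
Assume \eqref{eq:hyp}, and put $\Lambda=1+D^{2/3}B^{5/6}M^{-1}$. Then
\[
\cB\ll T^\eps M^2HK\Lambda^{1/4}\big(B^{7/12}D^{-1/3}+B^{3/8}+B^{3/4}D^{-1}\big).
\]
\end{proposition}

The proof occupies the rest of the section. We take $\eps$ small in terms of $\delta$.

\subsection{Localization}
Put $\rho=\max\{(D/B)^{1/3},B^{-1/4}\}$ and $\rho'=B^{-1/2}\rho^{-1}$. Then
\begin{equation}\label{eq:rho}
K^{-1}\le\rho'\le\rho\le T^{-\delta/4},\qquad B\rho^2\rho'^2=1,\qquad\rho^2\ge H/T,\qquad\rho'\le D^{-1/3}B^{-1/6}.
\end{equation}
For $\bb=(z_0,t_0,y_0,y_0')\in\mathbb R\times\cJ_1^3$ write
\[
z=z_0+\zeta,\qquad z'=z_0-t_0+\zeta',\qquad y=y_0+u,\qquad y'=y_0'+u'.
\]
The \emph{box} $\bb$ is defined by
\[
0\le\zeta<B\rho/T,\qquad0\le\zeta'<B\rho'/T,\qquad0\le u<\rho,\qquad0\le u'<\rho'.
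\]
It contains $O(1+D\rho)$ points $z$ and $O(1+D\rho')$ points $z'$. From now on, sums over $z,z',k,k'$ are restricted to the box, and $\int d\bb$ is taken over $z_0\bmod\varpi$ and $(t_0,y_0,y_0')\in\cJ_1^3$. Let $\cB_\bb$ be the sum of the summand in \eqref{eq:B} over the box. The boxes containing a given term have measure $(B\rho\rho'/T)^2=B/T^2$, so
\begin{equation}\label{eq:avg}
\cB=\frac{T^2}B\int\cB_\bb\,d\bb.
\end{equation}

Define
\[
\lambda=Tt_0^{-3/2},\qquad b=\frac{\Theta_{yy'y'}}{\Theta_{yyy'}}(t_0,y_0,y_0'),\qquad f''(x)=\frac Bb\,\Theta_{yy'}(t_0,y_0+x,y_0'),\qquad f(0)=f'(0)=0.
\]
By \eqref{eq:nondeg} we have $b\asymp1$ and $f'',f'''\asymp B$. All derivatives of $f$ are $O(B)$.

\begin{lemma}\label{lem:normal}
On a fixed dilate of the box,
\begin{align*}
P(z-z',y,y')={}&P(t_0+\zeta,y,y_0')+P(t_0-\zeta',y_0,y')-P(t_0,y_0,y_0')\\
&+\lambda(\zeta u'+\zeta'u)+f(u+bu')-f(u)-f(bu')+R,
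\end{align*}
where $R$ and all its derivatives in the rescaled variables $T\zeta/B\rho$, $T\zeta'/B\rho'$, $u/\rho$, $u'/\rho'$ are $O(1)$.
\end{lemma}

\begin{proof}
By the fundamental theorem of calculus, $R$ is the integral over $0\le\alpha,\alpha'\le1$ of
\[
-\zeta\zeta'P_{tt}+\zeta u'(P_{ty'}-\lambda)-\zeta'u(P_{ty}+\lambda)+uu'\big(P_{yy'}-bf''(\alpha u+b\alpha'u')\big),
\]
the derivatives of $P$ being taken at $(t_0+\alpha\zeta-\alpha'\zeta',y_0+\alpha u,y_0'+\alpha'u')$. Here $P_{tt}\ll T$, while $P_{ty'}-\lambda$ and $P_{ty}+\lambda$ are $O(B)$. So the first three terms are $\ll B^2\rho\rho'/T=B^{3/2}/T\le1$. In the last term we may replace the first argument of $P_{yy'}$ by $t_0$, with an error of at most the same size. What remains is $Buu'E(\alpha u,\alpha'u')$, where
\[
E(x,x')=\Theta_{yy'}(t_0,y_0+x,y_0'+x')-\Theta_{yy'}(t_0,y_0+x+bx',y_0').
\]
Now $E(x,0)=0$, and $E_{x'}(0,0)=0$ by the choice of $b$. Hence $E=xx'E_1+x'^2E_2$, where $E_1,E_2$ have bounded derivatives, and this term is $\ll B\rho^2\rho'^2=1$. Differentiation in the rescaled variables preserves each of these bounds.
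\end{proof}

Multiply $\Omega\,e(R)$ by a smooth cut-off equal to $1$ on the box, and expand it in a Fourier series, with fixed periods, in the four rescaled variables and $s/M,s'/M$. By Lemma~\ref{lem:normal} the coefficient of index $\mathbf j\in\Z^6$ is $O((1+|\mathbf j|)^{-7})$, uniformly in $\bb$. It therefore suffices to bound $\int|\cB_\bb|\,d\bb$ after deleting $\Omega\,e(R)$ and replacing $a(z,k)$ and $\overline{a(z',k')}$ by $\omega_z\alpha(z,k)$ and $\omega'_{z'}\alpha'(z',k')$. Here $\omega_z,\omega'_{z'}$ have modulus $1$ and may depend on $\bb$. The numbers $\alpha,\alpha'$ have modulus $1$ and are independent of $\bb$, and
\begin{equation}\label{eq:coef}
\alpha'(z',k')\,e(k'^2\bar r'/s')\quad\text{depends only on $s'$ and $k'$.}
\end{equation}

\subsection{Reduction to mean values}
Put
\begin{align*}
g_z(\xi)&=\sum_k\alpha(z,k)\,e\big(P(t_0+\zeta,y,y_0')+\xi u\big),\\
U_z(u)&=\sum_{z',k'}\omega'_{z'}\alpha'(z',k')\,e\big(P(t_0-\zeta',y_0,y')+\lambda(\zeta u'+\zeta'u)+f(u+bu')-f(u)-f(bu')\big),
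\end{align*}
where in the second line $u$ is a real variable. Let $\chi_0$ be a smooth cut-off at scale $\rho$ with $0\le\chi_0\le1$, equal to $1$ on $[0,\rho]$ and supported in $[-\rho,2\rho]$. By Lemma~\ref{lem:normal} and Fourier inversion,
\[
|\cB_\bb|\le\sum_z\Big|\int g_z(\xi)\,\widehat{\chi_0U_z}(\xi)\,d\xi\Big|.
\]
The $u$-derivatives of the phases in $U_z$ are $O(B\rho')$, and $1/\rho\le B\rho'$. So the range $|\xi|>T^\eps B\rho'$ is negligible. By \eqref{eq:avg}, Cauchy's inequality and Plancherel's theorem, it remains to bound
\begin{equation}\label{eq:I1I2}
\frac{T^2}B(I_1I_2)^{1/2},\qquad I_1=\int\sum_z\int_{|\xi|\le T^\eps B\rho'}|g_z|^2\,d\xi\,d\bb,\qquad I_2=\int\sum_z\int|\chi_0U_z|^2\,du\,d\bb.
\end{equation}

Next we diagonalize $I_2$. Let $F(w)=\chi(w/\rho)e(f(w))$, where the fixed function $\chi\in C_0^\infty(\mathbb R)$ equals $1$ on a sufficiently large interval about $0$. With $w=u+bu'$ we have
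\[
\zeta u'+\zeta'u=(\zeta/b+\zeta')w-\zeta u/b-b\zeta'u'.
\]
On the support of $\chi_0$ we may write $F(w)$ for $e(f(w))$ in $U_z(u)e(f(u)+\lambda\zeta u/b)$. The resulting function of $u\in\mathbb R$ has Fourier transform $\sum_{z'}W_{z,z'}(p)\,\omega'_{z'}G_{z'}(p)$, where
\begin{align*}
W_{z,z'}(p)&=\hat F(p-\lambda\zeta/b-\lambda\zeta'),\\
G_{z'}(p)&=\sum_{k'}\alpha'(z',k')\,e\big(P(t_0-\zeta',y_0,y')-f(bu')+(p-\lambda\zeta')bu'\big).
\end{align*}
The second derivative test gives $\hat F\ll B^{-1/2}$. Since $B\rho^2\ge1$, integration by parts shows that the range $|p|>T^\eps B\rho$ is negligible. We write $\iint$ for the integral over $\bb$ and $|p|\le T^\eps B\rho$, and put
\[
\cG=\sum_{z'}|G_{z'}|^2,\qquad\Xi=\sum_{z_1'\ne z_2'}\Big|\sum_zW_{z,z_1'}\overline{W_{z,z_2'}}\Big|^2.
\]
Apply Plancherel's theorem, expand the square, and use Cauchy's inequality on the terms $z_1'\ne z_2'$. Up to a negligible error this gives
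\begin{equation}\label{eq:I2}
I_2\ll\frac{1+D\rho}B\iint\cG+\Big(\iint\Xi\Big)^{1/2}\Big(\iint\cG^2\Big)^{1/2}.
\end{equation}

\subsection{The mean values}

\begin{lemma}\label{lem:moments}
We have $I_1\ll T^\eps\varpi BDK\rho^2\rho'$, and for $j=1,2$,
\[
\iint\sum_{z'}|G_{z'}|^{2j}\ll T^\eps\varpi BD\rho\rho'\,(K\rho')^j\Lambda^{j-1}.
\]
\end{lemma}

\begin{proof}
In each case we majorize the condition $t_0\in\cJ_1$ by a smooth weight.

Expand $|g_z|^2$ and integrate over $t_0$ first. For $k_1\ne k_2$ the phase has derivative $\asymp T|y_1-y_2|\gg T/K\ge T^\delta$, and its higher derivatives are no larger in order. These terms are negligible. The diagonal contributes $O(K\rho)$ after integration over $y_0$. The integral over $z_0$ of the number of $z$ in the box is $\ll M^2B\rho/T=\varpi D\rho$, and $\xi$ runs over an interval of length $2T^\eps B\rho'$. This proves the first bound.

For the other two, replace the integral over $z_0$ and the sum over $z'$ in the box by a sum over $z'\in\cZ\bmod\varpi$ and an integral over $0\le\zeta'<B\rho'/T$. Since $M^2B\rho'/T=\varpi D\rho'$, it suffices to prove, for fixed $\zeta',y_0,p$, that
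\begin{equation}\label{eq:mom}
\sum_{s'}\ \sideset{}{^*}\sum_{r'\bmod s'}\int_{\cJ_1^2}|G_{z'}(p)|^{2j}\,dt_0\,dy_0'\ll T^\eps M^2(K\rho')^j\Lambda^{j-1}.
\end{equation}
The phase in $G_{z'}$ is now independent of $r'$. By Taylor's theorem it equals
\[
\phi_0(t_0)+u'\big(-2T(t_0-\zeta')^{-1/2}+\phi_1(t_0)\big)+u'^2\phi_2(t_0,u'),
\]
where $\phi_1\ll T^\eps B$ and $\phi_2\ll B$, together with all $t_0$-derivatives. For $j=1$ only the diagonal survives the integration over $t_0$, as before, and \eqref{eq:mom} follows.

For $j=2$ we get a sum over $k_1,\dots,k_4\asymp K$ with mutual distances $O(K\rho')$. Each quadruple occurs for a set of $y_0'$ of measure at most $\rho'$. Since $B\rho'^2\ge1$, the integral over $t_0$ is negligible unless
\[
|k_1^{1/2}+k_2^{1/2}-k_3^{1/2}-k_4^{1/2}|\le T^{\eps-1}B\rho'^2K^{1/2}.
\]
By \eqref{eq:RS} this leaves $O(T^\eps K^2DB\rho'^2)$ quadruples. By \eqref{eq:coef} the sum over $r'$ is a Ramanujan sum of modulus $s'$ and argument $n=k_1^2+k_2^2-k_3^2-k_4^2$, so it is at most $(s',n)$ in absolute value. If $n\ne0$, then $\sum_{s'}(s',n)\ll T^\eps M$. If $n=0$, there are $O(K^2\rho')$ choices of $k_1,k_2$, and then $O(T^\eps)$ choices of $k_3,k_4$. The left side of \eqref{eq:mom} is therefore
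\[
\ll T^\eps\rho'\big(M^2K^2\rho'+MK^2DB\rho'^2\big)=T^\eps M^2(K\rho')^2\Big(1+\frac{DB\rho'}M\Big).
\]
By \eqref{eq:rho} the last factor is at most $\Lambda$.
\end{proof}

The next lemma expresses the almost orthogonality of the columns of $(W_{z,z'})$.

\begin{lemma}\label{lem:Xi}
We have $\displaystyle\iint\Xi\ll T^\eps\,\frac{\varpi D^2\rho^2\rho'}B\Big(D\rho'+\frac{D^2}B\Big)$.
\end{lemma}

\begin{proof}
Fix $z_0,t_0,y_0'$, and let $n,n'$ be the numbers of $z,z'$ in the box. Fix also $z_1'\ne z_2'$, and put $\tau=\lambda(z_1'-z_2')$. Then $|\tau|\gg T/H\ge\rho^{-2}$. None of these quantities depends on $y_0$. By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int_{\mathbb R}\Big|\sum_zW_{z,z_1'}\overline{W_{z,z_2'}}\Big|^2dp=\int_{\mathbb R}|A(w)|^2\Big|\sum_ze\Big(\frac{\lambda\zeta w}b\Big)\Big|^2dw,
\end{equation}
where $A(w)=\int F(x+w)\overline{F(x)}e(\tau x)\,dx$. In this integral $x,w\ll\rho$, and the phase $\phi(x)=f(x+w)-f(x)+\tau x$ satisfies
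\[
\phi'(x)=wf''(0)+\tau+O(B|w|\rho),\qquad|\phi''(x)|\asymp B|w|,\qquad\phi^{(j)}(x)\ll B|w|\quad(j\ge3).
\]
As $\rho^2|\tau|\gg1$, repeated integration by parts shows that $A(w)$ is negligible unless
\[
|wf''(0)+\tau|\le T^\eps\rho\,(B|w|+|\tau|).
\]
In that case $B|w|\asymp|\tau|$, and the second derivative test gives $|A(w)|^2\ll|\tau|^{-1}$. Moreover $v=w/b$ then satisfies $|v|\asymp|\tau|/B$ and
\[
Bv\,\Theta_{yy'}(t_0,y_0,y_0')+\tau\ll T^\eps\rho|\tau|.
\]
For given $v$ this confines $y_0$ to an interval of length $O(T^\eps\rho)$, because $\Theta_{yyy'}\ge c_0$. The numbers $\lambda\zeta$ are $\gg T/H$ apart. So, by \eqref{eq:MV}, the integral of \eqref{eq:planch} over $y_0$ is
\[
\ll\frac{T^\eps\rho}{|\tau|}\int_{|v|\ll|\tau|/B}\Big|\sum_ze(\lambda\zeta v)\Big|^2dv\ll\frac{T^\eps\rho}{|\tau|}\Big(\frac{|\tau|}B+\frac HT\Big)n=\frac{T^\eps\rho}B\Big(1+\frac D{|\tau|}\Big)n.
\]
For each $z_1'$ there are $O(D\rho')$ points $z_2'\ne z_1'$, and the $j$-th nearest has $|\tau|\gg jB/D$. The sum over $z_1',z_2'$ is thus $\ll T^\eps\rho B^{-1}(D\rho'+D^2/B)\,nn'$. Finally $\int n'\,dt_0\ll D\rho'$ for each $z_0$, and $\int n\,dz_0\ll\varpi D\rho$.
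\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bil}]
If $\Xi$ is not identically zero, then some box contains two points $z'$, so that $D\rho'\gg1$ and $\cG^2\ll D\rho'\sum_{z'}|G_{z'}|^4$. In all cases, therefore, \eqref{eq:I2} and Lemmas~\ref{lem:moments} and~\ref{lem:Xi} give
\[
I_2\ll T^\eps\varpi DK\rho\rho'^2J,\qquad J=1+D\rho+\Lambda^{1/2}\Big(D^3\rho\rho'^2+\frac{D^4\rho\rho'}B\Big)^{1/2}.
\]
Since $\rho\rho'=B^{-1/2}$ and $T=HB/D$, the quantity \eqref{eq:I1I2} is
\[
\ll T^{2+\eps}\varpi DKB^{-5/4}J^{1/2}=T^\eps M^2HKB^{3/4}D^{-1}J^{1/2}.
\]
If $\rho=B^{-1/4}$, then $B\ge D^4$ and $D\rho\le1$. Otherwise $D\rho=D^{4/3}B^{-1/3}$. In both cases $D^3\rho\rho'^2=D^3/(B\rho)\le D^{8/3}B^{-2/3}$. Hence $J\ll\Lambda^{1/2}(1+D^{4/3}B^{-1/3}+D^2B^{-3/4})$, which gives the stated bound.
\end{proof}

\section{Double sums of Kloosterman sums}\label{sec:kl}

This section contains the proof of Theorem~\ref{thm:kl}. We may suppose that $X$ is large.

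\subsection{The critical range}
Write $\Delta=X^{1/2-\eta}$ and $K=X^{1/4+\kappa}$. Then $\eta\le\frac1{21}$, and
\[
Q=X^{3/4+\kappa-\eta},\qquad T=KX/Q=X^{1/2+\eta},\qquad D=K^2/T=X^{2\kappa-\eta}.
\]
We must show that $|\cS|^2\ll X^{3/4+\eps}(1+X^{5\eta/18})$. Lemma~\ref{lem:known} gives
\[
|\cS|^2\ll X^{3/4+\eps}\min\{X^{\kappa-\eta},X^{2\eta-\kappa}\}\le X^{3/4+\eta/2+\eps}.
\]
We may therefore assume that
\begin{equation}\label{eq:range}
\eps\le\eta\le\tfrac1{21},\qquad\tfrac{23}{18}\eta\le\kappa\le\tfrac{31}{18}\eta.
\end{equation}
In this range $K^2\le QX^{-1/10}$ and $1\le D^2\le K$. Put
\[
H_0=X^{1/2+(18\kappa-40\eta)/17},\qquad N=Q^2/H_0.
\]
We shall prove that
\begin{equation}\label{eq:goal}
|\cS|^2\ll X^\eps N/K=X^{3/4+(6\eta-\kappa)/17+\eps}.
\end{equation}
This suffices, since $(6\eta-\kappa)/17\le5\eta/18$ by \eqref{eq:range}.

\subsection{Positivity and reciprocity}
For $h\ge1$ and $\alpha\in(\Z/h\Z)^\times$ let
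\[
\cL(h,\alpha)=\{(c,c')\in\Z^2:\ c'\equiv\alpha c\ (\mathrm{mod}\ h)\}.
\]
The following parametrization will be used twice, once in each direction.

\begin{lemma}\label{lem:recip}
Consider the pairs of reduced fractions $a/c$, $a'/c'$ with $c,c'>0$ and $ac'-a'c=h$, modulo simultaneous translation by integers. They correspond bijectively to the pairs consisting of a class $\alpha\in(\Z/h\Z)^\times$ and a primitive vector $(c,c')$ of the lattice $\cL(h,\alpha)$ with $c,c'>0$. Under this correspondence
\begin{equation}\label{eq:recip}
\frac{\bar a}c\equiv\frac{c'}{ch}-\frac\alpha h,\qquad\frac{\bar a'}{c'}\equiv\frac{\bar\alpha}h-\frac c{c'h}\pmod1.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\gamma=\begin{psmallmatrix}a&*\\c&d\end{psmallmatrix}$ and $\gamma'=\begin{psmallmatrix}a'&*\\c'&d'\end{psmallmatrix}$ in $\mathrm{SL}_2(\Z)$. Then $\gamma^{-1}\gamma'=\begin{psmallmatrix}\alpha&*\\h&\alpha^*\end{psmallmatrix}$, where $\alpha\alpha^*\equiv1\pmod h$ and $\alpha\bmod h$ does not depend on the choices. We have $c'=c\alpha+dh$ and $c=c'\alpha^*-d'h$, which gives \eqref{eq:recip}. The vector $(c,c')=c(1,\alpha)+d(0,h)$ is primitive in $\cL(h,\alpha)$ because $(c,d)=1$. Conversely, $\alpha$ and $(c,c')$ determine $d$, hence $\gamma$ up to a translation, and $(a',c')^{\mathsf T}=\gamma(\alpha,h)^{\mathsf T}$.
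\end{proof}

Put $\cF(c,x)=\sum_k\Phi(k/K,c/Q)\,e(k^2x+kX/c)$. Fix a real even $V\in C_0^\infty(\mathbb R)$ with $\hat V\ge0$ on $\mathbb R$ and $\hat V\ge1$ on $[-1,1]$. For $j\ge1$, Poisson summation in $n$ gives
\begin{multline*}
0\le\frac{j^2}N\sum_{n\in\Z}\hat V\Big(\frac{j^2n}N\Big)\Big|\sum_{a/c\bmod1}e\Big(\frac{na}c\Big)\cF\Big(jc,\frac{\bar a}c\Big)\Big|^2\\
=\sum_{a/c\bmod1}\ \sum_{a'/c'}V\Big(\frac{N(ac'-a'c)}{j^2cc'}\Big)\cF\Big(jc,\frac{\bar a}c\Big)\overline{\cF\Big(jc',\frac{\bar a'}{c'}\Big)}.
\end{multline*}
For $j=n=1$ the inner sum on the left is $KQ\cS$. We now sum over all $j\ge1$. The right sides of \eqref{eq:recip} are unchanged when $(c,c')$ is multiplied by $j$, so this removes the condition of primitivity in Lemma~\ref{lem:recip}.

The terms $a/c=a'/c'$ contribute $V(0)\sum_c\sum_{d\bmod c}|\cF(c,d/c)|^2$. This is $O(Q^2K)$, since $k^2\equiv k'^2\pmod c$ forces $k=k'$ when $K^2\le QX^{-1/10}$. The terms with $ac'-a'c<0$ are conjugate to those with $ac'-a'c>0$. Hence
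\begin{equation}\label{eq:pos}
|KQ\cS|^2\ll N\big(Q^2K+|\mathcal O|\big),
\end{equation}
where
\begin{gather*}
\mathcal O=\sum_{h\ge1}\ \sideset{}{^*}\sum_{\alpha\bmod h}\ \sum_{k,k'}e\Big(-\frac{k^2\alpha+k'^2\bar\alpha}h\Big)\sum_{(c,c')\in\cL(h,\alpha)}\mathcal W(c,c')\,e\big(\phi(c,c')\big),\\
\mathcal W=\Phi\Big(\frac kK,\frac cQ\Big)\overline{\Phi\Big(\frac{k'}K,\frac{c'}Q\Big)}V\Big(\frac{Nh}{cc'}\Big),\qquad\phi=X\Big(\frac kc-\frac{k'}{c'}\Big)+\frac1h\Big(\frac{k^2c'}c+\frac{k'^2c}{c'}\Big).
\end{gather*}
Only $h\ll H_0$ occur. By \eqref{eq:pos}, the bound \eqref{eq:goal} follows from the next proposition.

\begin{proposition}\label{prop:off}
In the range \eqref{eq:range} we have $\mathcal O\ll X^\eps Q^2K$.
\end{proposition}

\subsection{The dual sum}
By Poisson summation, the inner sum in $\mathcal O$ equals
\begin{equation}\label{eq:poisson}
\frac1h\sum_{(m,m')\in\cL(h,\alpha)}\int_{\mathbb R^2}\mathcal W(c,c')\,e\Big(\phi(c,c')+\frac{m'c-mc'}h\Big)\,dc\,dc'.
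\end{equation}
The derivatives of the phase with respect to $c/Q$ and $c'/Q$ are
\begin{equation}\label{eq:grad}
\frac{m'Q}h-\frac{kXQ}{c^2}+O\Big(\frac{K^2}h\Big),\qquad-\frac{mQ}h+\frac{k'XQ}{c'^2}+O\Big(\frac{K^2}h\Big),
\end{equation}
and the two middle terms have size $\asymp T$.

Suppose that $m=m'=0$. By \eqref{eq:grad} the integral is negligible unless $h\ll D$. In that case put $c'=vc$. For fixed $v$ the phase is $X(k-k'/v)/c$ plus a constant, so integration by parts in $c$ bounds the integral by
\[
\ll Q^2\int_{v\asymp1}\Big(1+\frac TK\Big|k-\frac{k'}v\Big|\Big)^{-2}dv\ll\frac{Q^2}T.
\]
These terms contribute $\ll DK^2Q^2/T=D^2Q^2\le Q^2K$ to $\mathcal O$.

Suppose that $m'\ne0$. The first $O$-term in \eqref{eq:grad} is then $\ll X^{-1/10}|m'|Q/h$. By integration by parts we may discard all such terms except those with $m'>0$ and $m'\asymp hT/Q$. For these $h\gg Q/T$, so $K^2/h\ll TX^{-1/10}$, and the second expression in \eqref{eq:grad} allows us to assume also that $m>0$ and $m\asymp hT/Q$. The case $m\ne0$ is symmetric.

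Write $(m,m')=\ell(s,s')$ with $\ell\ge1$ and $(s,s')$ primitive in $\cL(h,\alpha)$. Insert the partition of unity $\psi(h/H)$, where $H$ is a power of $2$ with $Q/T\ll H\ll H_0$, and put
\[
M=\frac{HT}{\ell Q},\qquad B=\frac{K^2}H\ll TX^{-1/10}.
\]
By the preceding paragraph we may insert smooth cut-offs to $s,s'\asymp M$; in particular $M\gg1$. Let $\mathcal O(H,\ell)$ be the resulting part of $\mathcal O$.

\begin{lemma}\label{lem:dual}
Up to a negligible error, $\mathcal O(H,\ell)=Q^2(HT)^{-1}\cB$, where $\cB$ has the form \eqref{eq:B}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:recip}, the data $(h,\alpha,s,s')$ correspond to the pairs of reduced fractions $r/s>r'/s'$ modulo translation, with $h=rs'-r's$. Define $z,z',y,y'$ as in Section~\ref{sec:bil}, and put $t=z-z'=M^2h/(Hss')$. Then $k^2s'/(sh)=By^4/t$, and \eqref{eq:recip} gives
\[
e\Big(-\frac{k^2\alpha+k'^2\bar\alpha}h\Big)=a(z,k)\overline{a(z',k')}\,e\Big(-\frac Bt(y^4+y'^4)\Big).
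\]
In \eqref{eq:poisson} substitute $c=Q(s/M)y\sqrt t\,v$ and $c'=Q(s'/M)y'\sqrt t\,v'$. Then $h^{-1}dc\,dc'=Q^2H^{-1}yy'\,dv\,dv'$. The total phase, including the last factor above, becomes
\[
\frac T{\sqrt t}\Big(y\Big(v+\frac1v\Big)-y'\Big(v'+\frac1{v'}\Big)\Big)+\frac Bt\Big(y^3y'\frac{v'}v+yy'^3\frac v{v'}-y^4-y'^4\Big).
\]
Moreover
\[
\frac kK=\frac sMy^2,\qquad\frac hH=\frac{tss'}{M^2},\qquad\frac{Nh}{cc'}=\frac H{H_0yy'vv'}.
\]
So the amplitude is a smooth function of $t,y,y',s/M,s'/M,v,v'$ with bounded derivatives, supported where all these variables are $\asymp1$.

The phase divided by $T$ is smooth in the small parameter $B/T$. For $B/T=0$ its only critical point with $v,v'>0$ is $v=v'=1$, which is non-degenerate. By the method of stationary phase with parameters \cite[Theorem 7.7.6]{Ho}, the integral over $v,v'$ is $T^{-1}\Omega\,e(P)$ up to a negligible error, where $\Omega$ is as in Section~\ref{sec:bil} and $P$ is the critical value. Expanding in $B/T$, we see that $P$ has the form \eqref{eq:P} with
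\[
\Theta=t^{-1}\big(y^3y'+yy'^3-y^4-y'^4\big)+O(B/T),
\]
and all derivatives of the error are $O(B/T)$ as well. Up to this error the three functions in \eqref{eq:nondeg} are $3(y^2+y'^2)/t$, $6y/t$ and $6y'/t$. Thus \eqref{eq:nondeg} holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:off}]
Note that $Q^2(HT)^{-1}\cdot M^2H=\ell^{-2}H^2T$. If $H\le Q(KT)^{-1/2}$, the trivial bound for $\cB$ gives $\mathcal O(H,\ell)\ll\ell^{-2}H^2TK^2\le\ell^{-2}Q^2K$.

Otherwise $B\le X^{1/8+3(\kappa+\eta)/2}\le X^{1/3}\le T^{2/3}$. Also $H\ll H_0\le TX^{-\eta}$ and $T^{1/2}\le K\le T^{2/3}$ by \eqref{eq:range}. So \eqref{eq:hyp} holds, with $\delta$ depending on $\eps$. Write $H=H_0/\nu$ with $\nu\gg1$, and put
\[
B_0=\frac{K^2}{H_0}=X^{(16\kappa+40\eta)/17},\qquad M_0=\frac{H_0T}Q=X^{1/4+(\kappa-6\eta)/17}.
\]
Then $B=\nu B_0$ and $M=M_0/(\ell\nu)$. We have
\[
D^{8/5}\le B_0,\qquad B_0\le D^4,\qquad D^{2/3}B_0^{5/6}\le M_0.
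\]
Indeed, these inequalities amount to $\kappa\le\frac74\eta$, $\kappa\ge\frac9{10}\eta$ and $35\kappa+28\eta\le\frac{17}4$, all of which follow from \eqref{eq:range}. By the first two, the bracket in Proposition~\ref{prop:bil} is $\ll\nu^{3/4}B_0^{7/12}D^{-1/3}$. By the third, $\Lambda\ll\ell\nu^{11/6}$. Our choice of $H_0$ gives $H_0^2TB_0^{7/12}D^{-1/3}=Q^2$, and therefore
\[
\mathcal O(H,\ell)\ll X^\eps\ell^{-7/4}\nu^{-19/24}Q^2K.
\]
Summation over $\ell$ and the $O(\log X)$ values of $H$ proves the proposition, and with it Theorem~\ref{thm:kl}.
\end{proof}

\section{Short sums of \texorpdfstring{$L(1,n^2-4)$}{L-values}}\label{sec:boundary}

We now return to class numbers. Fix a smooth function $w$ supported in $[-2,2]$. For large $X$ and $1\le\Delta\le X^{1/2}$ put
\[
\cE(\Delta)=\sum_nw\Big(\frac{n-X}\Delta\Big)L(1,n^2-4)-\Delta\hat w(0).
\]
The first bound below is new; the other two are smooth versions of bounds in \cite{Ka}.

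\begin{proposition}\label{prop:short}
The following estimates hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\Delta\ge X^{16/35}$, then $\cE(\Delta)\ll X^{4/9+\eps}\Delta^{-5/36}$.
\item We have $\cE(\Delta)\ll X^\eps(X^{1/3}+\Delta^{5/6})$.
\item Under the hypothesis of Theorem~\ref{thm:zf}, $\cE(\Delta)\ll X^\eps\Delta^{1/(3-2\sigma)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $1\le Z\le X$. By \eqref{eq:lambda} and Poisson summation in $n$,
\[
\sum_nw\Big(\frac{n-X}\Delta\Big)\sum_q\frac{\lambda_q(n^2-4)}qe^{-q/Z}=\Delta\sum_{l,c\ge1}\frac{e^{-l^2c/Z}}{l^2c^2}\sum_{k\in\Z}\hat w\Big(-\frac{k\Delta}c\Big)S(k^2,1;c)\,e\Big(\frac{kX}c\Big).
\]
Since $S(0,1;c)=\mu(c)$, the terms $k=0$ give $\Delta\hat w(0)+O(\Delta Z^{-1/2})$. For $k>0$ write $\Delta/c^2=(kc)^{-1}(k\Delta/c)$ and insert $\psi(k/K)\psi(c/Q)$. The function $\xi\hat w(-\xi)$ decays rapidly with all its derivatives. So for any fixed $A$ each piece has the form
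\[
l^{-2}\Big(1+\frac{\Delta K}Q+\frac QZ\Big)^{-A}\cS(K,Q),
\]
with an admissible weight $\Phi$ in \eqref{eq:S}. The terms $k<0$ give complex conjugates of such expressions. Weil's bound now shows that
\[
\cE(\Delta)\ll X^\eps Z^{1/2}+\Delta Z^{-1/2}+\sum_{|n-X|\le2\Delta}|\cI_Z(n)|.
\]
Parts (ii) and (iii) follow from Lemma~\ref{lem:tail}, with $Z=X^{2/3}$ and $Z=\Delta^{2/(3-2\sigma)}$ respectively.

For (i) take $Z=X^{11/12}$. By Lemma~\ref{lem:tail}(i), the terms $\cI_Z(n)$ contribute $O(X^{3/8+\eps})$. We may discard the pieces with $Q>X$ or $Q/K<\Delta X^{-\eps}$. Since $\frac{16}{35}>\frac{19}{42}$, Theorem~\ref{thm:kl} applies to the rest, and bounds each by $O(l^{-2}X^\eps(X^{4/9}\Delta^{-5/36}+X^{3/8}))$. The first term dominates because $\Delta\le X^{1/2}$.
\end{proof}

\section{Removal of the smoothing and proofs of the theorems}\label{sec:proofs}

The two theorems differ only in the bound used for the shortest intervals, so we deduce them from one statement.

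\subsection{Passage to the sharp sum}

\begin{proposition}\label{prop:transfer}
Let $\frac34\le\beta\le\frac56$. Suppose that $\cE(\Delta)\ll X^\eps(X^{3/8}+\Delta^\beta)$ for $1\le\Delta\le X^{1/2}$ and every fixed $w$. Then \eqref{eq:pgt} holds with
\[
\vartheta=\frac12+\frac{8\beta}{36\beta+5}.
\]
\end{proposition}

\begin{proof}
The number $\Delta^*=X^{16/(36\beta+5)}$ lies in $[X^{16/35},X^{1/2}]$. Use the hypothesis for $\Delta\le\Delta^*$, and Proposition~\ref{prop:short}(i) for $\Delta\ge\Delta^*$. Since $\vartheta\ge\frac{11}{16}$, we obtain
\begin{equation}\label{eq:unif}
\cE(\Delta)\ll X^{2\vartheta-1+\eps}\qquad(1\le\Delta\le X^{1/2}).
\end{equation}

Put $X(u)=(x+u)^{1/2}+(x+u)^{-1/2}$, $X=X(0)$ and $\Delta_j=2^{-j}X^{1/2}$. Let $U$ be smooth and real, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Apply \eqref{eq:smooth} with $Y=5x^{3/4}$ and
\[
g(u)=-\frac d{du}U\Big(\frac{X(u)-X}{\Delta_0}\Big)\qquad(u>0).
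\]
By \eqref{eq:KB} this gives
\[
\Psi_\Gamma(x)-x=\int_0^\infty U\Big(\frac{X(u)-X}{\Delta_0}\Big)du-2\sum_{n>X}U\Big(\frac{n-X}{\Delta_0}\Big)\sqrt{n^2-4}\,L(1,n^2-4)+O(x^{11/16+\eps}).
\]
Here $\sqrt{n^2-4}=X+O(\Delta_0)$ and $1/X'(u)=2X+O(\Delta_0)$, and the two $O$-terms contribute $O(X^{1+\eps})$. Let $w(v)=U(v)-U(2v)$, and choose $J$ with $1\le\Delta_J<2$. Then
\[
U(v/\Delta_0)=\sum_{0\le j<J}w(v/\Delta_j)+U(v/\Delta_J),
\]
and the last term also contributes $O(X^{1+\eps})$. Hence
\[
\Psi_\Gamma(x)-x=-2X\sum_{0\le j<J}\cE(\Delta_j)+O(x^{11/16+\eps}),
\]
which is $O(x^{\vartheta+\eps})$ by \eqref{eq:unif}.
\end{proof}

\subsection{The two exponents}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:zf}]
By Proposition~\ref{prop:short}(ii), Proposition~\ref{prop:transfer} applies with $\beta=\frac56$, and gives $\vartheta=\frac{29}{42}$. Under the hypothesis of Theorem~\ref{thm:zf}, Proposition~\ref{prop:short}(iii) allows $\beta=1/(3-2\sigma)\in[\frac34,\frac56]$, which gives $\vartheta=\frac12+8/(51-10\sigma)$. This proves \eqref{eq:pgt} in both cases. By partial summation, the number of primitive classes of norm at most $x$ is $\mathrm{li}(x)+O(x^{\vartheta+\eps})$. Each discriminant $d$ accounts for $h(d)$ of these classes, all of norm $\varepsilon_d^2$ \cite{Sa}, and \eqref{eq:sarnak} follows.
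\end{proof}

\begin{table}[ht]
\centering
\small
\begin{tabular}{@{}lllcc@{}}
\toprule
Hypothesis & $\beta$ & $\Delta^*$ & $\vartheta$ in \cite{Ka} & $\vartheta$ here\\
\midrule
None & $\frac56$ & $X^{16/35}$ & $\frac9{13}$ & $\frac{29}{42}$\\[4pt]
No zeros in $\mathrm{Re}\,s>\frac78$ & $\frac45$ & $X^{80/169}$ & $\frac{29}{42}$ & $\frac{233}{338}$\\
\bottomrule
\end{tabular}
\vspace{6pt}
\caption{The parameters in Proposition~\ref{prop:transfer}. The largest error comes from intervals of traces of length $\Delta^*$.}\label{tab}
\end{table}

\end{document}
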